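\documentclass[12pt,letterpaper,leqno]{amsart}
\usepackage{amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Uniqueness for the energy-critical MKG]{The Uniqueness of Finite Energy Weak Solutions to the Energy-critical Maxwell--Klein--Gordon System}
\author{Claude}
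\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finite energy weak solution of the Maxwell--Klein--Gordon system on $\R^{1+4}$ is gauge equivalent to one of the global strong solutions of Oh--Tataru and Krieger--L\"uhrmann. We assume no smallness, no strong continuity in time, no energy inequality and no Strichartz bound. Unconditional uniqueness in the energy class was previously known in the subcritical dimension three. In dimension four, uniqueness was known among strong limits of smooth solutions. The proof carries over the uniform frequency localization method which X.~Chen and Holmer introduced for the energy-critical Gross--Pitaevskii hierarchy. That method needs estimates one full derivative below the energy, which are not available here. We replace them by Lipschitz bounds for local gauge invariant observables, obtained from energy level estimates by symplectic duality.
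\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Global solutions of arbitrary finite energy to the Maxwell--Klein--Gordon system (MKG)
\begin{equation}\label{MKG}
\partial^{\beta}F_{\alpha\beta}=J_\alpha:=\im(\phi\overline{D_\alpha\phi}),\qquad \Box_A\phi:=D^\alpha D_\alpha\phi=0\qquad\text{in }\R\times\R^4
\end{equation}
were constructed in \cite{KST,OT1,OT2,OT3,KL} as strong limits of smooth solutions. We call them \emph{strong solutions}. To our knowledge, it has remained open whether \eqref{MKG} has any other solutions of finite energy. Here $\phi$ is complex valued, $A=A_\alpha dx^\alpha$ is a real one-form, $D_\alpha=\partial_\alpha+iA_\alpha$, and $F_{\alpha\beta}=\partial_\alpha A_\beta-\partial_\beta A_\alpha$. Greek indices run over $0,\dots,4$ and are raised with $\mathrm{diag}(-1,1,1,1,1)$, Latin indices run over $1,\dots,4$, and $A_x=(A_1,\dots,A_4)$. The energy
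\[
\cE=\frac12\int_{\R^4}\Big(\sum_{\alpha<\beta}F_{\alpha\beta}^2+\sum_\alpha|D_\alpha\phi|^2\Big)dx
\]
is invariant under the scaling $(A,\phi)\mapsto\lambda(A,\phi)(\lambda t,\lambda x)$ of \eqref{MKG}, so the problem is energy-critical. In this paper, we show that there are no other solutions.

\begin{theorem}\label{Thm:Main}
Let $I$ be an open interval. Suppose that $(A,\phi)$ satisfies the following conditions:

(a) $A_\alpha\in L^2_{loc}(I\times\R^4)$ and $\phi\in L^\infty_{loc}(I;L^4)$;

(b) the energy is locally bounded in time, that is, $F_{\alpha\beta},D_\alpha\phi\in L^\infty_{loc}(I;L^2)$;

(c) \eqref{MKG} holds in $I\times\R^4$ in the sense of distributions.

\noindent Then there is a real $\theta\in H^1_{loc}(I\times\R^4)$ such that $(A-d\theta,e^{i\theta}\phi)$ agrees almost everywhere with a global strong solution.
\end{theorem}

Condition (a) gives the equation a meaning and fixes the behavior of $\phi$ at spatial infinity. It imposes no gauge.

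We prove Theorem \ref{Thm:Main} in the Coulomb gauge $\dv A_x=0$, with the unknown
\[
U=(A_x,v,\phi,\pi),\qquad v=\partial_tA_x,\qquad\pi=D_0\phi .
\]
Write $\rho=J_0=\im(\phi\bar\pi)$, and let $\cP$ be the projection onto divergence free fields. Then $A_0=(-\Delta)^{-1}\rho$, the electric field $E_j=F_{0j}$ is $E=v-\nabla A_0$, and \eqref{MKG} becomes
\begin{equation}\label{CG}
\partial_tU=X(U):=\big(v,\ \Delta A_x+\cP J_x,\ \pi-iA_0\phi,\ D_jD_j\phi-iA_0\pi\big).
\end{equation}
Let $\dot H^1=\{u\in L^4(\R^4):\nabla u\in L^2\}$. With the subscript $df$ for divergence free fields, define the Hilbert spaces
\[
\cH=\dot H^1_{df}\times L^2_{df}\times\dot H^1\times L^2,\qquad
\cH^-=L^2_{df}\times\dot H^{-1}_{df}\times L^2\times\dot H^{-1}.
\]
Since $\dot H^1\subset L^4$ and $L^{4/3}\subset\dot H^{-1}$, we have $A_0\in\dot H^1$, and $X$ is a continuous polynomial map from $\cH$ to $\cH^-$. A \emph{weak solution} of \eqref{CG} is a distributional solution $U\in L^\infty_{loc}(I;\cH)$. After a change on a null set of times, it is weakly continuous in $\cH$ and satisfies
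\begin{equation}\label{integral}
U(t)-U(s)=\int_s^tX(U(r))\,dr\quad\text{in }\cH^-,\qquad s,t\in I.
\end{equation}
We always use this representative. Let $\Phi_t$ be the flow of strong solutions on $\cH$, recalled in Theorem \ref{Thm:Flow}. A change of gauge reduces Theorem \ref{Thm:Main} to the following theorem.

\begin{theorem}\label{Thm:Coulomb}
Every weak solution $U$ of \eqref{CG} on an open interval $I$ satisfies
\[
U(t)=\Phi_{t-s}U(s),\qquad s,t\in I.
\]
In particular, $U$ is determined by its value at one time, belongs to $C(I;\cH)$, and conserves energy.
\end{theorem}

\begin{corollary}\label{Cor:Weak}
If $U_n\rightharpoonup U$ weakly in $\cH$, then $\Phi_tU_n\rightharpoonup\Phi_tU$ weakly in $\cH$ for every $t$.
\end{corollary}

MKG describes a charged scalar field coupled to electromagnetism. A solution obtained from an approximation scheme by compactness usually inherits an energy bound and little else. To identify such a limit, one needs uniqueness in the energy class itself. Following Kato \cite{Kato}, this is called unconditional uniqueness.

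In 1994, Klainerman and Machedon \cite{KM} proved global well-posedness for finite energy data in three space dimensions, with uniqueness under additional space-time bounds. In 2003, Masmoudi and Nakanishi \cite{MN} proved unconditional uniqueness there. In that dimension the energy lies half a derivative above scaling.

In four space dimensions, Selberg \cite{Selberg} proved local well-posedness slightly above the energy space in 2002. In 2004, Rodnianski and Tao \cite{RT} reached the critical regularity for small data in dimensions six and higher, using a parametrix for the magnetic wave equation. Krieger, Sterbenz, and Tataru \cite{KST} then solved the small energy problem on $\R^{1+4}$ by combining such a parametrix with a trilinear cancellation found by Machedon and Sterbenz \cite{MS}. In 2015, Oh and Tataru \cite{OT1,OT2,OT3} and, independently, Krieger and L\"uhrmann \cite{KL} treated arbitrary finite energy. Uniqueness in this theory is among strong limits of smooth solutions, which are called admissible solutions in \cite{OT1}.

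At critical regularity, unconditional uniqueness was proved by Planchon \cite{Pl} for semilinear wave equations and by Masmoudi and Planchon \cite{MP} for wave maps, in dimensions where the endpoint Strichartz estimate holds. In 2018, X.~Chen and Holmer \cite{CH} found a different route while deriving the energy-critical nonlinear Schr\"odinger equation (NLS) on $\mathbb{T}^3$ from quantum many-body dynamics; see also \cite{CH2,CSZ}. Two features of their proof are the basis of this paper. First, smallness of the solution is replaced by \emph{uniform in time frequency localization} (UTFL): only the part above one fixed frequency has to be small. Second, the nonlinearity of the rough solution is estimated just once, by Sobolev's inequality, in the weak norm in which its time derivative lies.

In 2026, X.~Chen, Holmer, and Shen \cite{CHS} recast this argument without the hierarchy and proved uniqueness of $L^\infty_tH^1_x$ solutions to the defocusing energy-critical NLS in dimensions three and four. Their paper is the closest to ours in method. They show that the strong flow is Lipschitz in $H^{-1}$ on frequency localized sets, and deduce that $t\mapsto\Phi_{T-t}u(t)$ is constant. A comparison of this type was used earlier for conservation laws by Bressan \cite{Br}. We also note that the symplectic form, which is one of our tools, appears in the recent uniqueness work of Luo and Zheng \cite{LZ} on the cubic NLS.

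We now describe the difficulties for MKG. The term $A_x\cdot\nabla\phi$ is not treated perturbatively even for small strong solutions, so we cannot expand around the free flow as in \cite{CH}. To follow \cite{CHS} instead, we would want
\begin{equation}\label{wish}
\|\Phi_tU-\Phi_tU'\|_{\cH^-}\lesssim\|U-U'\|_{\cH^-}.
\end{equation}
The existing theory does not give \eqref{wish}, and a direct attempt runs into false endpoint estimates. For example, to put $A_0-A_0'$ in $L^2$ one would have to put $(\phi-\phi')\bar\pi$ in $\dot H^{-2}$. This product is a general $L^1$ function, and $L^1(\R^4)\not\subset\dot H^{-2}(\R^4)$.

We prove \eqref{wish} only after testing against a smooth observable. By symplectic duality, the tested estimate follows from an energy level bound for one particular linearized solution. The Maxwell datum of that solution is a test function. Its free evolution therefore lies in $L^1_tL^\infty_x$ and does not have to enter the parametrix. This lets us use the estimates of \cite{KST} as they stand.

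Those estimates concern small data. UTFL allows us to cut a large datum down to a small one on a ball whose radius is uniform in time. The cut-off must respect the Gauss law and be Lipschitz in $\cH^-$, in spite of the endpoint failure above. Moreover, the Coulomb gauge is nonlocal, so the observables must be gauge invariant.

\subsection{Outline of the Paper}

In \S\ref{sec:flow}, we recall the strong flow and define the local observables. In \S\ref{sec:duality}, we prove Theorem \ref{Thm:Small}, the $\cH^-$ Lipschitz bound for observables of small solutions. In \S\ref{sec:large}, we extend it to large frequency localized data. In \S\ref{sec:uniqueness}, we prove uniqueness under UTFL, first for the potential and then for the scalar field. We then remove the UTFL assumption by a Baire category argument, which proves Theorem \ref{Thm:Coulomb}. Appendix \ref{sec:gauge} contains the change of gauge which gives Theorem \ref{Thm:Main}.

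Apart from standard facts, the proof uses two published results, stated as Theorems \ref{Thm:Flow} and \ref{Thm:KST}. Throughout, $B_r$ is the open ball of radius $r$ about the origin, $\Box=\Delta-\partial_t^2$, and $\|\psi[0]\|=\|\psi(0)\|_{\dot H^1}+\|\partial_t\psi(0)\|_{L^2}$.

\section{The Strong Flow and Local Observables}\label{sec:flow}

Let $\cH^\infty$ be the dense set of $U\in\cH$ whose components lie in $H^\infty=\bigcap_mH^m$.

\begin{theorem}[\cite{OT1,OT2,OT3}; see also \cite{KL}]\label{Thm:Flow}
There is a continuous map $\Phi:\R\times\cH\to\cH$, with $\Phi_0=\mathrm{id}$ and $\Phi_{t+s}=\Phi_t\Phi_s$, such that $t\mapsto\Phi_tU$ solves \eqref{CG} and conserves $\cE$. If $U\in\cH^\infty$, then $t\mapsto\Phi_tU$ is continuous with values in every $H^m$.
\end{theorem}

In those papers the data are $(A_x,E,\phi,\pi)$, subject to $\dv A_x=0$ and $\dv E=\rho$. Setting $v=\cP E$ gives our variables. In these variables
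\[
\cE(U)=\frac12\int|v|^2+|\nabla A_x|^2+|\nabla A_0|^2+|\pi|^2+|D_x\phi|^2 .
\]
The diamagnetic and Sobolev inequalities give $\|\phi\|_{L^4}\lesssim\|D_x\phi\|_{L^2}$. Hence
\begin{equation}\label{coercive}
\|U\|_\cH\lesssim\cE(U)^{1/2}+\cE(U),\qquad\cE(U)\lesssim\|U\|_\cH^2+\|U\|_\cH^4 .
\end{equation}

For $m\geq3$, we have $\|A_0\|_{L^\infty}+\|\nabla A_0\|_{H^{m+1}}\lesssim\|\phi\|_{H^{m+1}}\|\pi\|_{H^m}$. Thus, on $H^{m+1}_{df}\times H^m_{df}\times H^{m+1}\times H^m$, system \eqref{CG} is the free wave equation perturbed by a continuous polynomial map of that space into itself. By the standard semilinear theory, $\cH^\infty$ solutions are smooth, are unique in their class, and depend smoothly on their data in these spaces. By density, $\Phi$ is then compatible with translations and scaling on all of $\cH$.

For $W=(a,w,\psi,p)$ and $W'=(a',w',\psi',p')$, define the symplectic form
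\[
\omega(W,W')=\int a\cdot w'-w\cdot a'+\re(\psi\bar p'-p\bar\psi').
\]
It pairs $\cH^-$ with $\cH$:
\begin{equation}\label{pairing}
|\omega(W,W')|\lesssim\|W\|_{\cH^-}\|W'\|_{\cH}.
\end{equation}
The variation of $\frac12\int|\nabla A_0|^2$ in the direction $W$ is $\int A_0\im(\psi\bar\pi+\phi\bar p)$. Using this, one checks that $d\cE_U(W)=\omega(X(U),W)$. Let $W(t)$ and $W'(t)$ be $\cH^\infty$ solutions of \eqref{CG} linearized around the same $\cH^\infty$ solution. Then
\begin{equation}\label{symplectic}
\frac{d}{dt}\omega(W,W')=d^2\cE(W,W')-d^2\cE(W',W)=0 .
\end{equation}

\begin{definition}
A local observable is a function on $\cH$ of the form
\[
\ell(U)=\int f\cdot A_x+f_0\,\rho ,
\]
where $f\in C_c^\infty(\R^4;\R^4)$ is divergence free and $f_0\in C_c^\infty(\R^4;\R)$. Its support is the union of the supports of $f$ and $f_0$.
\end{definition}

Such an $\ell$ is continuous on $\cH$. It is gauge invariant because $\dv f=0$. Its differential is
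\begin{equation}\label{Xi}
d\ell_U(W)=\omega(W,\Xi(U)),\qquad\Xi(U)=(0,f,if_0\phi,if_0\pi).
\end{equation}
Smooth solutions satisfy $\partial_t\rho=\dv J_x$, so along them $\frac{d}{dt}\ell=\int f\cdot v-\nabla f_0\cdot J_x$. Since $\|J_x\|_{L^{4/3}}\lesssim\cE$, density gives
\begin{equation}\label{timeLip}
|\ell(\Phi_sU)-\ell(\Phi_{s'}U)|\leq C_\ell(1+\cE(U))|s-s'|,\qquad U\in\cH.
\end{equation}

We need finite speed of propagation only for smooth solutions, where it is classical.

\begin{lemma}\label{Lem:Speed}
Let $U,\tilde U\in\cH^\infty$ have the same $(A_x,E,\phi,\pi)$ in $B_2$. Then there is a smooth real $\theta$, vanishing at $t=0$, such that the corresponding solutions satisfy $(\tilde A,\tilde\phi)=(A-d\theta,e^{i\theta}\phi)$ in $\{|x|+|t|<2\}$.
\end{lemma}

\begin{proof}
Transform the two solutions by $\theta_1=\int_0^tA_0\,ds$ and $\tilde\theta_1=\int_0^t\tilde A_0\,ds$ respectively. This makes the time component of each potential zero and keeps the initial values of $(A_x,E,\phi,\pi)$. With $\pi_j=D_j\phi$, both transformed solutions satisfy
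\begin{align*}
&\partial_tA_j=E_j,&&\partial_tE_j=\partial_kF_{kj}+\im(\phi\bar\pi_j),&&\partial_tF_{jk}=\partial_jE_k-\partial_kE_j,\\
&\partial_t\phi=\pi,&&\partial_t\pi=\partial_j\pi_j+iA_j\pi_j,&&\partial_t\pi_j=\partial_j\pi+iA_j\pi+iE_j\phi .
\end{align*}
This is a semilinear symmetric hyperbolic system with speed of propagation one. Its two smooth solutions agree initially in $B_2$, so they agree in the double cone. Take $\theta=\theta_1-\tilde\theta_1$.
\end{proof}

\section{Weak Lipschitz Bounds via Duality}\label{sec:duality}

\begin{theorem}\label{Thm:Small}
There is an $\varepsilon_1>0$ such that, for every local observable $\ell$, every $s\in\R$, and all $U,U'\in\cH^\infty$ with $\|U\|_\cH,\|U'\|_\cH\leq\varepsilon_1$, we have
\[
|\ell(\Phi_sU)-\ell(\Phi_sU')|\leq C_\ell\|U-U'\|_{\cH^-}.
\]
\end{theorem}

We deduce Theorem \ref{Thm:Small} from part (a) of the following proposition. Part (b) will be used to identify the scalar field.

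\begin{proposition}\label{Prop:Energy}
There is an $\varepsilon_2>0$ such that the following holds for $U\in\cH^\infty$ with $\|U\|_\cH\leq\varepsilon_2$.

(a) Let $f\in C_c^\infty(\R^4;\R^4)$ be divergence free and let $\tau\in\R$. If $U'=U+(0,\tau f,\psi_0,p_0)\in\cH^\infty$ and $\|U'\|_\cH\leq\varepsilon_2$, then
\[
\sup_{t\in\R}\|\Phi_tU'-\Phi_tU\|_\cH\leq C_f|\tau|+C\big(\|\psi_0\|_{\dot H^1}+\|p_0\|_{L^2}\big).
\]

(b) Let $A$ be the potential of $\Phi_tU$, and let $\eta_0,\eta_1\in C_c^\infty(\R^4)$. The solution of $\Box_A\eta=0$ with $(\eta,D_0\eta)(0)=(\eta_0,\eta_1)$ satisfies, for all $t$,
\begin{equation}\label{linear}
\|\eta(t)\|_{L^4}+\sum_\alpha\|D_\alpha\eta(t)\|_{L^2}\lesssim\|\eta_0\|_{\dot H^1}+\|\eta_1\|_{L^2}.
\end{equation}
\end{proposition}

We prove Proposition \ref{Prop:Energy} in \S\ref{sec:proofEnergy}. Assume it for the moment. By \eqref{coercive} and conservation of energy, we can choose $\varepsilon_1$ so that $\|U\|_\cH\leq\varepsilon_1$ implies $\|\Phi_sU\|_\cH\leq\varepsilon_2/2$ for all $s$. For $0\leq r\leq1$, put $U^r=(1-r)U+rU'$ and $Z=\Phi_sU^r$. Define
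\[
W(t)=\partial_r\Phi_tU^r,\qquad W'(t)=\partial_\tau\Phi_{t-s}\big(Z+\tau\Xi(Z)\big)\big|_{\tau=0}.
\]
Both solve the equation linearized around $\Phi_tU^r$, and $W(0)=U'-U$, $W'(s)=\Xi(Z)$. By \eqref{Xi} and \eqref{symplectic},
\[
\partial_r\ell(\Phi_sU^r)=\omega(W(s),W'(s))=\omega(U'-U,W'(0)).
\]
The perturbation $\tau\Xi(Z)$ has the form allowed in Proposition \ref{Prop:Energy}(a), and multiplication by $f_0$ is bounded on $\dot H^1$ and on $L^2$. Apply the proposition, divide by $|\tau|$, and let $\tau\to0$. We get $\|W'(0)\|_\cH\leq C_\ell$. Theorem \ref{Thm:Small} now follows from \eqref{pairing} and an integration in $r$.

\subsection{Tools to Prove Proposition \ref{Prop:Energy}}

We recall the estimates which drive the iteration in \cite{KST}. In them, $\partial_tA_0$ is computed from its own elliptic equation. Accordingly, by a \emph{potential} we mean in this section a tuple of real functions $B=(B_0,B_x,\dot B_0)$ on $\R^{1+4}$. For a solution of MKG, the last entry is $\partial_tA_0$. A vector field $b$ is regarded as the potential $(0,b,0)$. Put
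\[
Q(B)\psi=2iB^\alpha\partial_\alpha\psi-i\dot B_0\psi ,
\]
so that $\Box_A=\Box+Q(A)-A^\alpha A_\alpha$ in the Coulomb gauge. Given a current $j=(j_0,j_x)$, let $\bB[j]$ be the potential $B$ defined by
\[
B_0=(-\Delta)^{-1}j_0,\qquad\dot B_0=(-\Delta)^{-1}\dv j_x,\qquad-\Box B_x=\cP j_x,
\]
with zero Cauchy data for $B_x$ at $t=0$. We use the quadratic and cubic currents
\[
q_\alpha(\phi_1,\phi_2)=\tfrac12\im(\phi_1\partial_\alpha\bar\phi_2+\phi_2\partial_\alpha\bar\phi_1),\qquad
c_\alpha(B,\phi_1,\phi_2)=B_\alpha\re(\phi_1\bar\phi_2).
\]
Let $P_k$ be the smooth Littlewood--Paley projection to $|\xi|\sim2^k$.

\begin{theorem}[\cite{KST}]\label{Thm:KST}
There are Banach spaces $S$ and $N$ of distributions on $\R^{1+4}$, a Banach space $\cY$ of potentials, and constants $\varepsilon_0,C_*>0$ with the following properties.

(i) (Embeddings.) We have
\begin{gather*}
\|\psi\|_{L^\infty\dot H^1}+\|\partial_t\psi\|_{L^\infty L^2}\lesssim\|\psi\|_S,\qquad
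\|B_x\|_S+\|B_0\|_{L^\infty\dot H^1}\lesssim\|B\|_\cY,\\
\|G\|_N\lesssim\|G\|_{L^1L^2}+\sum_{k\in\mathbb{Z}}2^{-k/2}\|P_kG\|_{L^2L^2}.
\end{gather*}

(ii) (Linear estimates.) Let $b$ be a real divergence free solution of $\Box b=0$ with $H^\infty$ data, and put $\Box_b^p=\Box+2i\sum_kP_{<k-C_*}b\cdot\nabla P_k$. Then
\[
\|b\|_\cY\lesssim\|b[0]\|,\qquad\|(\Box+2ib\cdot\nabla-\Box^p_b)\psi\|_N\lesssim\|b[0]\|\,\|\psi\|_S .
\]
If $\|b[0]\|\leq\varepsilon_0$, then for $G\in N$ and data in $\dot H^1\times L^2$, the solution of $\Box^p_b\psi=G$ satisfies $\|\psi\|_S\lesssim\|\psi[0]\|+\|G\|_N$.

(iii) (Multilinear estimates.) Write $\tn{j}=\|\bB[j]\|_\cY+\|Q(\bB[j])\|_{S\to N}$. Then
\begin{align*}
\tn{q(\phi_1,\phi_2)}&\lesssim\|\phi_1\|_S\|\phi_2\|_S,\\
\tn{c(B,\phi_1,\phi_2)}&\lesssim\|B\|_\cY\|\phi_1\|_S\|\phi_2\|_S,\\
\|B^\alpha B'_\alpha\psi\|_N&\lesssim\|B\|_\cY\|B'\|_\cY\|\psi\|_S.
\end{align*}

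(iv) (Small solutions.) If $U\in\cH^\infty$ and $\|U\|_\cH\leq\varepsilon_0$, then the solution with datum $U$ satisfies $\|A\|_\cY+\|\phi\|_S\lesssim\|U\|_\cH$.
\end{theorem}

In the notation of \cite{KST}, our $S$ is $S^1$, our $N$ is their $N$ intersected with the high modulation space $\ell^1L^2\dot H^{-1/2}$, and $\cY$ measures $B_x$ in $S^1$ and $(B_0,\dot B_0)$ in $Y^1$. The bound on $Q(\bB[q])$ contains the cancellation of \cite{MS} between the temporal and spatial components. We use no property of these spaces other than (i)--(iv).

\subsection{Proof of Proposition \ref{Prop:Energy}}\label{sec:proofEnergy}

Write $\delta=\varepsilon_2$, and let $(A,\phi)$ be the solution with datum $U$. Let $b$ be the free wave with data $(A_x,v)(0)$. By \eqref{CG} and $\partial_t\rho=\dv J_x$,
\[
A=b+\bB[J],\qquad J=q(\phi,\phi)-c(A,\phi,\phi).
\]
Parts (iv) and (iii) of Theorem \ref{Thm:KST} give $\|A\|_\cY+\|\phi\|_S\lesssim\delta$ and $\tn{J}\lesssim\delta^2$.

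\subsubsection{Estimate for the Linear Equation}

Since
\[
\Box_A-\Box^p_b=(\Box+2ib\cdot\nabla-\Box_b^p)+Q(\bB[J])-A^\alpha A_\alpha ,
\]
we have $\|\Box_A-\Box^p_b\|_{S\to N}\lesssim\delta$. For small $\delta$, part (ii) and a Neumann series give a solution of $\Box_A\psi=G$ with prescribed data and
\begin{equation}\label{boxA}
\|\psi\|_S\lesssim\|\psi[0]\|+\|G\|_N .
\end{equation}
This is the only solution which is locally bounded in $\dot H^1\times L^2$. Indeed, $U\in\cH^\infty$, so $A_\alpha\in L^\infty\cap L^4$ and $\partial_tA_0\in L^4$ locally uniformly in time. The energy inequality for $\Box$ and Gronwall's inequality therefore apply to the difference of two solutions. Taking $G=0$ in \eqref{boxA} and using $\|A_\alpha\|_{L^\infty L^4}\lesssim\delta$, we obtain \eqref{linear}. This proves (b).

\subsubsection{Estimate for the Difference}

Let $(A',\phi')$ be the solution with datum $U'$, and put $a=A'-A$ and $\psi=\phi'-\phi$. By (iv), $\|a\|_\cY$ and $\|\psi\|_S$ are finite. We have
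\begin{gather*}
a=\tau z+\bB[J'-J],\qquad z=|\nabla|^{-1}\sin(t|\nabla|)f,\\
J'-J=q(\psi,\phi+\phi')-c(A',\psi,\phi+\phi')-c(a,\phi,\phi).
\end{gather*}
Hence
\begin{equation}\label{diffA}
\tn{J'-J}\lesssim\delta\|\psi\|_S+\delta^2\|a\|_\cY,\qquad\|a\|_\cY\leq C_f|\tau|+\tn{J'-J}.
\end{equation}
The equation for $\psi$ is
\begin{equation}\label{diffeq}
\Box_A\psi=(\Box_A-\Box_{A'})\phi'=-2i\tau z\cdot\nabla\phi'-Q(\bB[J'-J])\phi'+a^\alpha(A+A')_\alpha\phi'.
\end{equation}

Theorem \ref{Thm:KST} would not control the first term on the right if $z$ were a general finite energy free wave. Here $f\in C_c^\infty$, so $\|z(t)\|_{L^2}\leq C_f$ and, by the dispersive estimate, $\|z(t)\|_{L^\infty}\leq C_f\langle t\rangle^{-3/2}$. Interpolation gives $\|z(t)\|_{L^4}\leq C_f\langle t\rangle^{-3/4}$. Since $\nabla\phi'\in L^\infty L^2$, the function $G=z\cdot\nabla\phi'$ satisfies
\[
\|G\|_{L^1L^2}+\|G\|_{L^2L^2}+\|G\|_{L^2L^{4/3}}\leq C_f .
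\]
By (i) and Bernstein's inequality,
\[
\|G\|_N\lesssim\|G\|_{L^1L^2}+\sum_{k\geq0}2^{-k/2}\|G\|_{L^2L^2}+\sum_{k<0}2^{k/2}\|G\|_{L^2L^{4/3}}\leq C_f .
\]
Applying \eqref{boxA} and (iii) to \eqref{diffeq}, we reach
\begin{equation}\label{diffphi}
\|\psi\|_S\lesssim\|\psi[0]\|+C_f|\tau|+\delta\tn{J'-J}+\delta^2\|a\|_\cY .
\end{equation}
If $\delta$ is smaller than an absolute constant, then \eqref{diffA} and \eqref{diffphi} give
\[
\|a\|_\cY+\|\psi\|_S\lesssim\|\psi[0]\|+C_f|\tau| .
\]

It remains to pass between $\partial_t\psi$ and $\pi'-\pi=\partial_t\psi+i(a_0\phi'+A_0\psi)$. At $t=0$, the equation for $A_0$ gives $\|a_0\|_{L^4}\lesssim\|\rho'-\rho\|_{L^{4/3}}\lesssim\|\psi_0\|_{\dot H^1}+\|p_0\|_{L^2}$. Thus $\|\psi[0]\|$ obeys the same bound. At every time, (i) gives $\|\Phi_tU'-\Phi_tU\|_\cH\lesssim\|a\|_\cY+\|\psi\|_S$. We have proved (a), and hence Proposition \ref{Prop:Energy} and Theorem \ref{Thm:Small}.

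\section{Large Data via Frequency Localization}\label{sec:large}

Let $\Pi_{>M}$ be the sharp Fourier projection to $|\xi|>M$. Define the open set
\[
\cK(C_0,M,\varepsilon)=\{U\in\cH:\ \|U\|_\cH<C_0,\ \|\Pi_{>M}U\|_\cH<\varepsilon\}.
\]
Scaling by $\lambda$ maps it onto $\cK(C_0,\lambda M,\varepsilon)$, so it is enough to consider $M=\varepsilon$.

\begin{theorem}\label{Thm:Large}
For every $C_0\geq1$, there is an $\varepsilon=\varepsilon(C_0)\in(0,1]$ such that the following holds for $\cK=\cK(C_0,\varepsilon,\varepsilon)$.

(a) Let $\ell$ be a local observable supported in an open ball of radius $1$. If $U,U'\in\cK$, $U-U'\in\cH^-$ and $|s|\leq\frac12$, then
\[
|\ell(\Phi_sU)-\ell(\Phi_sU')|\leq C_\ell C_0\|U-U'\|_{\cH^-}.
\]

(b) Let $U\in\cK\cap\cH^\infty$, and let $A$ be the potential of $\Phi_tU$. If $\eta_0,\eta_1\in C_c^\infty$ are supported in an open ball of radius $1$, then the solution of $\Box_A\eta=0$ with $(\eta,D_0\eta)(0)=(\eta_0,\eta_1)$ satisfies \eqref{linear} for $|t|\leq\frac12$.
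\end{theorem}

The proof uses the following truncation. Reducing to small data by modifying the datum outside a ball is the excision and gluing idea of Oh and Tataru \cite{OT1}. We need a version which is Lipschitz in $\cH^-$.

\begin{lemma}\label{Lem:Trunc}
Let $C_0\geq1$, $0<\varepsilon\leq1$ and $\cK=\cK(C_0,\varepsilon,\varepsilon)$. There is a map $\cT:\cK\cap\cH^\infty\to\cH^\infty$ such that $U$ and $\cT U$ have the same $(A_x,E,\phi,\pi)$ in $B_2$, and
\begin{align}
\|\cT U\|_\cH&\lesssim C_0^2\varepsilon,\label{Tsmall}\\
\|\cT U-\cT U'\|_{\cH^-}&\lesssim C_0\|U-U'\|_{\cH^-}.\label{TLip}
\end{align}
\end{lemma}

We first show that Lemma \ref{Lem:Trunc} implies Theorem \ref{Thm:Large}. By \eqref{Tsmall}, we can fix $\varepsilon$ so that $\|\cT U\|_\cH\leq\min(\varepsilon_1,\varepsilon_2)$. By translation invariance, we may assume that the ball is $B_1$.

For (a), let first $U,U'\in\cK\cap\cH^\infty$. Lemma \ref{Lem:Speed} and the gauge invariance of $\ell$ give $\ell(\Phi_sU)=\ell(\Phi_s\cT U)$, and likewise for $U'$. The estimate then follows from Theorem \ref{Thm:Small} and \eqref{TLip}. For general $U,U'$, restrict both to the frequencies $1/n\leq|\xi|\leq n$. This produces elements of $\cK\cap\cH^\infty$, does not increase their $\cH^-$ distance, and converges in $\cH$ as $n\to\infty$. We pass to the limit by the continuity of $\Phi_s$ and $\ell$.

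For (b), let $\tilde A$ be the potential of $\Phi_t\cT U$. Solve $\Box_{\tilde A}\tilde\eta=0$ with $(\tilde\eta,\tilde D_0\tilde\eta)(0)=(\eta_0,\eta_1)$. By Proposition \ref{Prop:Energy}(b), $\tilde\eta$ satisfies \eqref{linear}. For $|t|\leq\frac12$, its support lies in $B_{1+|t|}\subset B_{2-|t|}$. With $\theta$ from Lemma \ref{Lem:Speed}, it follows that $\eta=e^{-i\theta}\tilde\eta$. The left side of \eqref{linear} is gauge invariant, so (b) is proved.

\subsection{Proof of Lemma \ref{Lem:Trunc}}

Split $U=U^H+U^L$ with $U^H=\Pi_{>\varepsilon}U$. The high part is already small, so we cut off only the low part, which is smooth. By Bernstein's inequality,
\begin{equation}\label{low}
\|U^L\|_{C^2(\R^4)}\lesssim C_0\varepsilon,\qquad\|(U-U')^L\|_{C^2(\R^4)}\lesssim\|U-U'\|_{\cH^-}.
\end{equation}

Fix real cut-offs $\chi_1\in C_c^\infty(B_3)$ and $\chi_2\in C_c^\infty(B_6)$, with $\chi_1=1$ on $B_2$ and $\chi_2=1$ on $B_5$. For a smooth divergence free field $u$ on $B_3$, set
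\[
m_{kj}(x)=\int_0^1r^2\big(x_ku_j(rx)-x_ju_k(rx)\big)dr,\qquad(\cR u)_j=\partial_k(\chi_1m_{kj}).
\]
The matrix $m$ is antisymmetric, and $\partial_km_{kj}=\int_0^1\frac{d}{dr}\big(r^3u_j(rx)\big)dr=u_j$. Therefore $\cR u\in C_c^\infty(B_3)$ is divergence free and equals $u$ on $B_2$. It depends linearly on $u$, and
\begin{equation}\label{R}
\|\cR u\|_{H^1}+\|\cR u\|_{\dot H^{-1}}\lesssim\|u\|_{C^2(B_3)}.
\end{equation}

Define first
\[
\tilde\phi=\phi^H+\chi_2\phi^L,\qquad\tilde\pi=\pi^H+\chi_2\pi^L,\qquad\tilde\rho=\im(\tilde\phi\bar{\tilde\pi}),\qquad\tilde A_0=(-\Delta)^{-1}\tilde\rho .
\]
Since $\tilde\rho=\rho$ on $B_5$, the function $h=A_0-\tilde A_0$ is harmonic there. Thus $\nabla h$ is smooth and divergence free on $B_5$, and we can define
\[
\cT U=(\tilde A_x,\tilde v,\tilde\phi,\tilde\pi),\qquad\tilde A_x=A_x^H+\cR A_x^L,\qquad\tilde v=v^H+\cR(v^L-\nabla h).
\]
Then $\cT U\in\cH^\infty$. On $B_2$, the components $A_x,\phi,\pi$ are unchanged, and
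\[
\tilde E=\tilde v-\nabla\tilde A_0=v-\nabla h-\nabla\tilde A_0=E .
\]

Apart from the term $\cR\nabla h$, the map $\cT$ is linear. By \eqref{low}, \eqref{R} and $L^{4/3}\subset\dot H^{-1}$, its linear part has $\cH$ norm $\lesssim C_0\varepsilon$ on $\cK$ and is bounded on $\cH^-$ with an absolute constant. By \eqref{R} again, it remains to estimate $\nabla h$ in $C^2(B_3)$.

Let $\Gamma(x)=(4\pi^2|x|^2)^{-1}$ be the fundamental solution of $-\Delta$. Let $\zeta$ be smooth, equal to $0$ on $B_4$ and to $1$ outside $B_5$. For $x\in B_3$ and a multi-index $\gamma$ with $1\leq|\gamma|\leq3$,
\[
\partial^\gamma h(x)=\int K(y)(\rho-\tilde\rho)(y)\,dy,\qquad K(y)=\zeta(y)(\partial^\gamma\Gamma)(x-y).
\]
Uniformly in $x$, we have $|K|+|\nabla K|\lesssim\langle y\rangle^{-3}$. The kernel is bounded because $\rho-\tilde\rho$ vanishes near $x$. This is why the endpoint failure described in the introduction does not appear.

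For the size of $h$, note that
\[
\|K\phi\|_{L^2}+\|K\tilde\phi\|_{L^2}\lesssim\|K\|_{L^4}\|\phi^H\|_{L^4}+\|K\|_{L^2}\|\phi^L\|_{L^\infty}\lesssim C_0\varepsilon ,
\]
while $\|\pi\|_{L^2}+\|\tilde\pi\|_{L^2}\lesssim C_0$. Hence $\|\nabla h\|_{C^2(B_3)}\lesssim C_0^2\varepsilon$, which proves \eqref{Tsmall}.

For the difference, we use $\|K\phi'\|_{\dot H^1}\lesssim(\|K\|_{L^\infty}+\|\nabla K\|_{L^4})\|\phi'\|_{\dot H^1}$ to get
\begin{align*}
\Big|\int K(\rho-\rho')\Big|&\leq\|\phi-\phi'\|_{L^2}\|K\pi\|_{L^2}+\|K\phi'\|_{\dot H^1}\|\pi-\pi'\|_{\dot H^{-1}}\\
&\lesssim C_0\|U-U'\|_{\cH^-}.
\end{align*}
By the bounds on the linear part of $\cT$, the same estimate holds for $\tilde\rho-\tilde\rho'$. Thus $\|\nabla h-\nabla h'\|_{C^2(B_3)}\lesssim C_0\|U-U'\|_{\cH^-}$, which proves \eqref{TLip}. We have established Lemma \ref{Lem:Trunc} and hence Theorem \ref{Thm:Large}.

\section{Uniqueness for Large Weak Solutions}\label{sec:uniqueness}

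\begin{definition}[UTFL]
A weak solution $U$ of \eqref{CG} satisfies UTFL at $t_*\in I$ if there are $C_0\geq1$ and $M>0$ such that $U(t)\in\cK(C_0,M,\varepsilon(C_0))$ for all $t$ near $t_*$. Here $\varepsilon(C_0)$ is given by Theorem \ref{Thm:Large}.
\end{definition}

This is the single threshold form of the condition in \cite{CH}; compare \cite[Proposition 2.1]{CHS}.

\begin{theorem}\label{Thm:UTFL}
If a weak solution $U$ satisfies UTFL at $t_*$, then $U(t)=\Phi_{t-t_*}U(t_*)$ for all $t$ near $t_*$.
\end{theorem}

We prove Theorem \ref{Thm:UTFL} in \S\ref{sec:through} and deduce Theorem \ref{Thm:Coulomb} in \S\ref{sec:remove}.

\subsection{Uniqueness under UTFL}\label{sec:through}

After a time translation and a rescaling, we have $t_*=0$ and $M=\varepsilon(C_0)$. Put $V(t)=\Phi_tU(0)$. Since $\cK$ is open, there is a $T_0\in(0,\frac12]$ such that $U(t),V(t)\in\cK$ for $|t|\leq T_0$. We show that $U(T)=V(T)$ for $0<T\leq T_0$. Negative $T$ is treated in the same way.

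\subsubsection{Identification of the Potential}

Let $\ell$ be a local observable supported in an open ball of radius $1$, and define
\[
g(t)=\ell(\Phi_{T-t}U(t)),\qquad0\leq t\leq T.
\]
By Theorem \ref{Thm:Large}(a), \eqref{timeLip} and \eqref{integral},
\begin{align*}
|g(t')-g(t)|&\leq|\ell(\Phi_{T-t'}U(t'))-\ell(\Phi_{T-t'}U(t))|+|\ell(\Phi_{T-t'}U(t))-\ell(\Phi_{T-t}U(t))|\\
&\leq C(\ell,C_0)|t'-t| .
\end{align*}
So $g$ is Lipschitz.

Almost every $t\in(0,T)$ is a Lebesgue point of $X(U(\cdot))\in L^\infty(0,T;\cH^-)$. Fix such a $t$. The map $r\mapsto X(\Phi_rU(t))$ is continuous in $\cH^-$. Hence, as $\sigma\downarrow0$,
\[
U(t+\sigma)-\Phi_\sigma U(t)=\int_0^\sigma\big[X(U(t+r))-X(\Phi_rU(t))\big]dr=o(\sigma)\quad\text{in }\cH^- .
\]
Also $\Phi_\sigma U(t)\in\cK$ for small $\sigma$. By the group property and Theorem \ref{Thm:Large}(a),
\[
|g(t+\sigma)-g(t)|=\big|\ell(\Phi_{T-t-\sigma}U(t+\sigma))-\ell(\Phi_{T-t-\sigma}\Phi_\sigma U(t))\big|=o(\sigma).
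\]
Thus $g'=0$ almost everywhere, and $\ell(U(T))=g(T)=g(0)=\ell(V(T))$.

Take $f=0$ and $f_0$ arbitrary. Then $U(T)$ and $V(T)$ have the same $\rho$, and so the same $A_0$. Next take $f_0=0$ and $f_j=\partial_km_{kj}$, where $m$ is an antisymmetric matrix of test functions. Then they have the same $F_{jk}$, and so the same $A_j=\Delta^{-1}\partial_kF_{kj}$. Since $T$ is arbitrary, $U$ and $V$ have a common potential $A$ on $[0,T_0]$. By \eqref{integral} and weak continuity, they also have the same $v=\partial_tA_x$ there.

\subsubsection{Identification of the Scalar Field}

Let $(\psi,p)$ be the difference of the $(\phi,\pi)$ components of $U$ and $V$. It is bounded and weakly continuous in $\dot H^1\times L^2$, vanishes at $t=0$, and solves the linear system
\[
\partial_t\psi=p-iA_0\psi,\qquad\partial_tp=D_jD_j\psi-iA_0p .
\]
Choose $V_n\in\cK\cap\cH^\infty$ with $V_n\to V(T)$ in $\cH$. Let $A^n$ be the potential of $\Phi_{t-T}V_n$, and let $D^n=\partial+iA^n$. By the continuity of $\Phi$, the difference $a^n=A^n-A$ tends to $0$ in $C([0,T];L^4)$.

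Let $\eta_0,\eta_1$ be test functions supported in an open ball of radius $1$. Solve $\Box_{A^n}\eta^n=0$ with $(\eta^n,D_0^n\eta^n)(T)=(\eta_0,\eta_1)$. The function $\eta^n$ is smooth and compactly supported in $x$, so we may test with it. We find
\begin{align*}
\frac{d}{dt}\int\big(p\,\overline{\eta^n}-\psi\,\overline{D_0^n\eta^n}\big)
&=\int D_j^n\psi\,\overline{D_j^n\eta^n}-D_j\psi\,\overline{D_j\eta^n}+ia_0^n\big(p\,\overline{\eta^n}-\psi\,\overline{D_0^n\eta^n}\big)\\
&=i\int a_j^n\big(\psi\,\overline{D_j^n\eta^n}-D_j\psi\,\overline{\eta^n}\big)+a_0^n\big(p\,\overline{\eta^n}-\psi\,\overline{D_0^n\eta^n}\big).
\end{align*}
By Theorem \ref{Thm:Large}(b), $\eta^n$ is bounded in $L^4$ and $D^n_\alpha\eta^n$ is bounded in $L^2$, uniformly in $n$ and $t\in[0,T]$. The two brackets in the last line are therefore bounded in $L^{4/3}$, and the right side tends to $0$ uniformly in $t$. Integrating over $[0,T]$ and letting $n\to\infty$ gives
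\[
\int\big(p(T)\bar\eta_0-\psi(T)\bar\eta_1\big)=0 .
\]
Hence $\psi(T)=p(T)=0$. This proves Theorem \ref{Thm:UTFL}.

\subsection{Concluding the Proof of Theorem \ref{Thm:Coulomb}}\label{sec:remove}

A weak solution satisfies UTFL at every time $t_*$ at which it is strongly continuous. Indeed, take $C_0=1+\|U(t_*)\|_\cH$, and then take $M$ with $\|\Pi_{>M}U(t_*)\|_\cH<\varepsilon(C_0)$. So Theorem \ref{Thm:UTFL} already gives uniqueness in $C(I;\cH)$. In \cite{CHS}, solutions which are only bounded in time are handled through the convexity of the NLS energy. We use Baire's theorem instead.

Let $O$ be the open set of times near which $t\mapsto\Phi_{-t}U(t)$ is constant, and let $\Sigma=I\setminus O$. We have to show that $\Sigma$ is empty. On each component of $O$ we have $U(t)=\Phi_tZ$ for some $Z\in\cH$. The flow is global and continuous, and $U$ is weakly continuous. Thus the same identity holds at those endpoints of the component which lie in $I$.

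Suppose that $\Sigma\neq\emptyset$. Then $\Sigma$ is locally compact, hence a Baire space. The function $t\mapsto\|U(t)\|_\cH$ is finite and lower semicontinuous, so its restriction to $\Sigma$ has a point of continuity $t_*$. Together with weak continuity, this shows that $U|_\Sigma$ is strongly continuous at $t_*$.

For $t\in I$, let $s(t)$ be the point of $\Sigma$ closest to $t$ in the closed interval between $t_*$ and $t$. Either $s(t)=t$, or $s(t)$ is an endpoint of the component of $O$ containing $t$. In both cases
\[
U(t)=\Phi_{t-s(t)}U(s(t)).
\]
As $t\to t_*$, we have $s(t)\to t_*$ within $\Sigma$, so $U(s(t))\to U(t_*)$ in $\cH$. The joint continuity of $\Phi$ now gives $U(t)\to U(t_*)$ in $\cH$. Hence $U$ satisfies UTFL at $t_*$, and Theorem \ref{Thm:UTFL} gives $t_*\in O$. This contradiction proves Theorem \ref{Thm:Coulomb}.

\begin{proof}[Proof of Corollary \ref{Cor:Weak}]
By \eqref{coercive}, the curves $\Phi_tU_n$ are uniformly bounded in $\cH$. By \eqref{integral}, their increments are uniformly Lipschitz in $\cH^-$. Every subsequence thus has a further subsequence which converges weakly, for every $t$, to some $\tilde U(t)$ with $\tilde U(0)=U$.

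The map $X:\cH\to\cH^-$ is weakly sequentially continuous. Indeed, by Rellich's theorem, weak convergence in $\cH$ implies convergence of $A_x$ and $\phi$ in $L^3_{loc}$. Then $\rho$ converges weakly in $L^{4/3}$, so $A_0$ converges weakly in $\dot H^1$ and strongly in $L^3_{loc}$. All the products in \eqref{CG} therefore pass to the limit. By dominated convergence in \eqref{integral}, $\tilde U$ is a weak solution. Theorem \ref{Thm:Coulomb} gives $\tilde U(t)=\Phi_tU$.
\end{proof}

\appendix

\section{Passing to the Coulomb Gauge}\label{sec:gauge}

We deduce Theorem \ref{Thm:Main} from Theorem \ref{Thm:Coulomb}. Let $(A,\phi)$ satisfy (a)--(c). Define
\[
A^C_\alpha=\Delta^{-1}\partial_kF_{k\alpha}\in L^\infty_{loc}(I;\dot H^1),
\]
and let $F^C=dA^C$. Antisymmetry of $F$ gives $\dv A^C_x=0$. The identity $\partial_\alpha F_{k\beta}-\partial_\beta F_{k\alpha}=\partial_kF_{\alpha\beta}$ gives $\Delta(F^C-F)=0$. After integration against a test function of $t$, the difference $F^C-F$ is harmonic and lies in $L^2+L^4$, so it vanishes. Thus $A-A^C$ is a closed one-form in $L^2_{loc}(I\times\R^4)$. It equals $d\theta$ for some real $\theta\in H^1_{loc}(I\times\R^4)$.

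Suppose that $Y_\alpha\in L^2_{loc}$ and $\partial^\alpha Y_\alpha\in L^1_{loc}$. Then
\[
\partial^\alpha(e^{i\theta}Y_\alpha)=e^{i\theta}\big(\partial^\alpha Y_\alpha+iY_\alpha\partial^\alpha\theta\big).
\]
To see this, approximate $\theta$ by smooth functions in $H^1_{loc}$ and almost everywhere, and use dominated convergence. The rule applies when $Y$ is $\phi$ times a constant covector, because $\partial_\alpha\phi=D_\alpha\phi-iA_\alpha\phi\in L^1_{loc}$. It also applies to $Y_\alpha=D_\alpha\phi$, because $\partial^\alpha D_\alpha\phi=-iA^\alpha D_\alpha\phi\in L^1_{loc}$. With $\phi^C=e^{i\theta}\phi$, we obtain $D^C_\alpha\phi^C=e^{i\theta}D_\alpha\phi$ and $\Box_{A^C}\phi^C=0$. So $(A^C,\phi^C)$ satisfies (a)--(c), and we drop the superscript.

Now $A_\alpha$ and $\phi$ lie in $L^\infty_{loc}(I;L^4)$. Hence $\partial_j\phi=D_j\phi-iA_j\phi$ and $v_j=\partial_tA_j=F_{0j}+\partial_jA_0$ lie in $L^\infty_{loc}(I;L^2)$. That is, $U=(A_x,v,\phi,D_0\phi)\in L^\infty_{loc}(I;\cH)$. The Maxwell equations read
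\[
-\Delta A_0=\rho,\qquad\partial_t(v-\nabla A_0)=\Delta A_x+J_x .
\]
The first gives $A_0=(-\Delta)^{-1}\rho$. Applying $\cP$ to the second gives the equation for $v$ in \eqref{CG}. The equation $\Box_A\phi=0$ is the equation for $\pi$. Therefore $U$ is a weak solution of \eqref{CG}, and by Theorem \ref{Thm:Coulomb} it is the restriction of a global strong solution. This proves Theorem \ref{Thm:Main}.

\end{document}
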